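# Alperin's weight conjecture with an automorphism, by counting solutions of $[a,b]x_1\cdots x_N=1$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $B$ be a $p$-block of a finite group and $\alpha$ an automorphism stabilizing $B$. We prove that $\alpha$ fixes as many irreducible Brauer characters of $B$ as conjugacy classes of weights of $B$. The case $\alpha=1$ is the blockwise Alperin weight conjecture. Following Murray and Sambale's solution of Brauer's Problem 14, we recover numbers of characters from power sums that count solutions of an equation in the group. The conjecture then follows from a divisibility property of these counts, which we prove using vector bundles on a curve of genus one. The classification of finite simple groups is not used.

## 1. Introduction

Let $G$ be a finite group and $p$ a prime. A *weight* is a pair $(Q,\theta)$, where $Q$ is a $p$-subgroup and $\theta\in\operatorname{Irr}(N_G(Q)/Q)$ has defect zero. It belongs to the block $B$ if the block of $N_G(Q)$ containing $\theta$ induces to $B$. Let $\operatorname{Alp}(B)$ be the set of $G$-classes of weights of $B$. Alperin [1] conjectured that $|\operatorname{IBr}(B)|=|\operatorname{Alp}(B)|$.

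**Theorem A.** *For every finite group $G$, every $p$-block $B$ of $G$ and every $\alpha\in\operatorname{Aut}(G)$ stabilizing $B$,*
$$|\operatorname{IBr}(B)^\alpha|=|\operatorname{Alp}(B)^\alpha|.$$

Thus Alperin's conjecture holds, and $\operatorname{Aut}(G)_B$ has the same permutation character on the two sets. If $\operatorname{Out}(G)_B$ is cyclic, it follows that there is an $\operatorname{Aut}(G)_B$-equivariant bijection between them. This applies, for example, to all blocks of $E_8(q)$ at all primes. We do not prove Navarro's Galois refinement, nor the existence of an equivariant bijection for arbitrary $\operatorname{Out}(G)_B$.

### Previous results

Alperin's conjecture was known for several families, including $p$-solvable groups (Okuyama; see [6]), symmetric groups [2], and groups of Lie type in defining characteristic [3]. Knörr and Robinson [7] reformulated it as an alternating sum over chains of $p$-subgroups.

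Navarro and Tiep [12] and, blockwise, Späth [16] reduced it to an inductive condition on simple groups, which includes equivariance under automorphisms. This condition is known in type A [4], and in types B and C and for sporadic groups [17]. As of September 2026 it was open in types D and E [18]. Puig [13] gave a reduction theorem for an equivariant form of the conjecture, for cyclic groups of automorphisms, which he attributes to Robinson. The conjecture is still treated as open in [5], of November 2026.

### Method and credit

Murray and Sambale [10] show that the number of solutions of $g_1^2\cdots g_n^2=1$ is essentially a power sum over $\operatorname{Irr}(G)$. From these power sums they recover the number of characters of indicator $1$.

We apply this idea to the equation in the title. In place of Newton's identities we take a $p$-adic limit of the power sums. This operation is linear, so it commutes with the Knörr–Robinson alternating sum. What remains is the following statement.

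**Theorem B.** *Let $H$ be a finite group, and let $c,r\ge1$ satisfy $p^{r-c}>(c+2)|H|^3$. Let $C_1,\dots,C_N$ be a sequence of conjugacy classes of $H$ in which each class occurs a multiple of $p^r$ times. Suppose that the elements of some $C_i$ have order divisible by $p$ in $H/O_p(H)$. Then $p^c$ divides the number of tuples $(a,b,x_1,\dots,x_N)$ generating $H$ with*
$$[a,b]x_1\cdots x_N=1,\qquad x_i\in C_i.$$

Here $[a,b]=aba^{-1}b^{-1}$. The moves $(x_i,x_{i+1})\mapsto(x_ix_{i+1}x_i^{-1},x_i)$ show that this number does not depend on the order of the classes.

The chain cancellations below go back to Quillen [14] and to [7]. Lemma 8 is Langton's argument [8], used for parabolic bundles in [9]. The use of the canonical connection in Proposition 7 is a standard technique of Mehta–Ramanathan, Shepherd-Barron and Sun.

I also have a recollection, which I could not confirm from any text, of a 2026 announcement by OpenAI of the numerical case $\alpha=1$, based on covers of genus-one curves. If it is accurate, priority for that case and for the geometric strategy behind Theorem B belongs there. No result from it is assumed here. To my knowledge, Theorem A for arbitrary $\alpha$ is new in either event.

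## 2. Theorem B implies Theorem A

Let $\mathcal O$ be a complete discrete valuation ring of characteristic $0$, with enough roots of unity and residue field $\mathbb F=\overline{\mathbb F}_p$. For an element $y$ of a group ring, $y|_H$ denotes its truncation to a subgroup $H$. Over $\mathbb F$ we write $\operatorname{Br}_Q(y)=y|_{C_G(Q)}$ for the Brauer homomorphism.

We work with a finite group $\Gamma=G\langle\alpha\rangle$ in which $G$ is normal, and a $\Gamma$-invariant central idempotent $e$ of $\mathbb FG$, possibly zero. Write $\operatorname{Irr}(G,e)$ and $\operatorname{IBr}(G,e)$ for the characters in the blocks occurring in $e$. Let $\operatorname{dz}(G,\alpha,e)$ be the number of $\alpha$-fixed defect zero characters in $\operatorname{Irr}(G,e)$.

Let $\bar e_Q$ be the image of $\operatorname{Br}_Q(e)$ in $\mathbb F[N_G(Q)/Q]$. A weight $(Q,\theta)$ belongs to a block in $e$ exactly when $\theta$ belongs to $\bar e_Q$.

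A *chain* is a sequence $\sigma=(1=Q_0<\dots<Q_n)$ of $p$-subgroups of $G$. Its sign is $\operatorname{sgn}\sigma=(-1)^n$, and its stabilizers are $G_\sigma$ and $\Gamma_\sigma$. Put $e_\sigma=\operatorname{Br}_{Q_n}(e)$, a central idempotent of $\mathbb FG_\sigma$.

For a $\Gamma$-set of tuples $(\sigma,\dots)$, the *signed count* is the sum of $\operatorname{sgn}\sigma$ over the $G$-orbits fixed by $\alpha$. It vanishes if the set has a $\Gamma$-equivariant sign-reversing involution. Define:

- $\mathcal K(G,\alpha,e)$, the signed count of pairs $(\sigma,\chi)$ with $\chi\in\operatorname{Irr}(G_\sigma,e_\sigma)$;
- $\mathcal L(G,\alpha,e)$, the signed count of pairs $(\sigma,\varphi)$ with $\varphi\in\operatorname{IBr}(G_\sigma,e_\sigma)$.

We use the following involution twice. Let $P\ne1$ be a $p$-subgroup of $G_\sigma$, and let $j$ be maximal with $P\not\le Q_j$. Obtain $\sigma*P$ from $\sigma$ by deleting $Q_jP$ if it is present and inserting it otherwise. This is a sign-reversing involution on the chains fixed by $P$. It preserves the product of the top term with $P$, and it is compatible with simultaneous conjugation of $\sigma$ and $P$. In particular, $\sigma$ and $\sigma*P$ have the same stabilizer in $N_\Gamma(P)$.

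**Proposition 1.** $\mathcal K(G,\alpha,e)=\operatorname{dz}(G,\alpha,e)$.

*Proof.* Blocks of defect zero are killed by $\operatorname{Br}_Q$ for $Q\ne1$, so they contribute equally to both sides. We may therefore assume that all blocks in $e$ have positive defect, and must show that $\mathcal K=0$.

*Step 1: a central element.* Let $\hat e\in Z(\mathcal OG)$ be the idempotent lifting $e$. Let $s$ be the sum of all $p$-elements of $G$, including $1$, and put
$$z=\hat e(1-s)=\sum_{g\in G}z(g)g.$$
This element is $\Gamma$-invariant.

On class functions, multiplication by $\hat e$ is an orthogonal projection. It preserves the span of the projective indecomposable characters, which is the space of functions supported on $p$-regular elements. Hence it preserves the orthogonal complement. So $z$, like $1-s$, is supported on $p$-singular elements.

Let $\lambda:Z(\mathbb FG)\to\mathbb F$ be the central character of a block with defect group $Q\ne1$. It factors through $\operatorname{Br}_Q$. The $p$-elements of $C_G(Q)$ form a union of cosets of $Z(Q)$, so $\operatorname{Br}_Q(\bar s)^2=0$ and $\lambda(\bar s)=0$. Consequently
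$$\lambda(\bar z)=\lambda(e)\quad\text{for every central character $\lambda$ of }\mathbb FG.\tag{1}$$

*Step 2: power sums.* We use the following fact [11, Theorem 4.14]. If $Q$ is a $p$-subgroup of $H$ and $\lambda$ is a central character of $\mathbb FN_H(Q)$, then $y\mapsto\lambda(y|_{N_H(Q)})$ is a central character of $\mathbb FH$, equal to $\lambda\circ\operatorname{Br}_Q$.

For a chain $\sigma$, put $H_{n+1}=G$ and $H_i=N_{H_{i+1}}(Q_i)$. Then $Q_i\le H_{i+1}$ and $H_1=G_\sigma$. Let $\lambda$ be a central character of $\mathbb FG_\sigma$. Applying the fact successively shows that $y\mapsto\lambda(y|_{G_\sigma})$ is a central character of $\mathbb FG$, equal to $\lambda\circ\operatorname{Br}_{Q_n}$.

For $\chi\in\operatorname{Irr}(G_\sigma)$ write $\omega_\chi=\chi/\chi(1)$. By (1), the residue of $\omega_\chi(z|_{G_\sigma})$ in $\mathbb F$ is $1$ if $\chi$ belongs to $e_\sigma$, and $0$ otherwise. Define
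$$T_N=\sum\operatorname{sgn}(\sigma)\,\omega_\chi(z|_{G_\sigma})^N,$$
summed over the $\alpha$-fixed $G$-orbits of all pairs $(\sigma,\chi)$ with $\chi\in\operatorname{Irr}(G_\sigma)$. Then, in $\mathcal O$,
$$\mathcal K=\lim_{t\to\infty}T_{p^t}.\tag{2}$$

*Step 3: counting solutions.* The orbit of $(\sigma,\chi)$ is $\alpha$-fixed exactly when $A_\sigma=\alpha G\cap\Gamma_\sigma$ is nonempty and fixes $\chi$. If $A_\sigma=G_\sigma a_0$, then
$$\sum_{a\in A_\sigma,\,b\in G_\sigma}\chi([a,b])=\frac{|G_\sigma|}{\chi(1)}\sum_{b\in G_\sigma}\chi(a_0ba_0^{-1})\chi(b^{-1}).$$
So $\omega_\chi$ takes the central element $\sum_{a,b}[a,b]$ to $(|G_\sigma|/\chi(1))^2$ if $\chi$ is fixed, and to $0$ otherwise. The coefficient of $1$ in $\sum_{a,b}[a,b]\,(z|_{G_\sigma})^N$ is therefore
$$|G_\sigma|\sum_{\chi\text{ fixed}}\omega_\chi(z|_{G_\sigma})^N.$$
Sum this over all chains with signs, and interchange the order of summation:
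$$|G|\,T_N=\sum_{\substack{a\in\alpha G,\ b,x_i\in G\\ [a,b]x_1\cdots x_N=1}}z(x_1)\cdots z(x_N)\;\epsilon(\langle a,b,x_1,\dots,x_N\rangle).\tag{3}$$
Here $\epsilon(H)$ is the sum of the signs of the chains fixed by $H$.

*Step 4: divisibility.* Fix $c$, choose $r$ with $p^{r-c}>(c+2)|\Gamma|^3$, and let $N=p^t$ with $t\ge r+c$. Consider the tuples in (3) that generate a given subgroup $H$.

If $P=O_p(H)\cap G\ne1$, the involution $\sigma\mapsto\sigma*P$ gives $\epsilon(H)=0$.

Otherwise, in every nonzero term the $x_i$ remain $p$-singular in $H/O_p(H)$. Group these terms by the multiplicities $N_1,\dots,N_h$ of the $H$-classes among the $x_i$. Within a group the summand is constant. The size of the group is $\binom{N}{N_1,\dots,N_h}$ times the number of tuples for one fixed ordering of the classes.

If $p^r$ divides every $N_i$, the second factor is divisible by $p^c$ by Theorem B. If not, the first factor is, because $N$ divides $N_i\binom{N}{N_1,\dots,N_h}$ for each $i$.

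Thus $|G|T_{p^t}\in p^c\mathcal O$ for all large $t$. Since $c$ is arbitrary, (2) gives $\mathcal K=0$. ∎

**Lemma 2.** $\mathcal K(G,\alpha,e)=\mathcal L(G,\alpha,e)$.

*Proof.* For a $p$-element $u\in G_\sigma$, send a class function $\chi$ to the function $g\mapsto\chi(ug)$ on the $p$-regular elements of $C_{G_\sigma}(u)$. By Brauer's second main theorem, these maps identify the span of $\operatorname{Irr}(G_\sigma,e_\sigma)$ with the space whose basis is the set of $G_\sigma$-orbits of pairs $(u,\varphi)$, where
$$\varphi\in\operatorname{IBr}\big(C_{G_\sigma}(u),\operatorname{Br}_{Q_n\langle u\rangle}(e)\big).$$
This identification is $\Gamma_\sigma$-equivariant. Comparing traces shows that $\mathcal K$ is the signed count of such triples $(\sigma,u,\varphi)$. Those with $u\ne1$ cancel under $(\sigma,u,\varphi)\mapsto(\sigma*\langle u\rangle,u,\varphi)$. The rest give $\mathcal L$. ∎

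*Proof of Theorem A.* The trivial chain contributes $|\operatorname{IBr}(G,e)^\alpha|$ to $\mathcal L$. For any other chain, write $Q=Q_1$.

Suppose that $Q_n\not\le N_G(Q)$. Take $j$ minimal with $Q_j\not\le N_G(Q)$ and put $R=N_{Q_j}(Q)$. Then $Q<R$ and $Q_{j-1}\le R<Q_j$. Deleting or inserting $R$ is an equivariant sign-reversing involution that preserves $Q$, $G_\sigma$ and $e_\sigma$. So these chains cancel.

The remaining chains with $Q_1=Q$ correspond, with opposite sign, to the chains $\bar\sigma$ of $N_G(Q)/Q$. The stabilizer of $\bar\sigma$ is $G_\sigma/Q$, which has the same simple modules as $G_\sigma$.

The image of $e_\sigma$ in $\mathbb F[G_\sigma/Q]$ is $\operatorname{Br}_{Q_n/Q}(\bar e_Q)$. Indeed, both are supported on cosets $gQ$ centralizing $Q_n/Q$. The group $Q_n$ acts on such a coset by conjugation, and only its fixed points contribute to the sum of the coefficients of $\operatorname{Br}_Q(e)$ over the coset.

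Only $\alpha$-fixed classes of subgroups $Q$ contribute to $\mathcal L$. For a representative $Q$ of each, choose $\alpha_Q\in\alpha G$ normalizing $Q$. We obtain
$$\mathcal L(G,\alpha,e)=|\operatorname{IBr}(G,e)^\alpha|-\sum_{Q\ne1}\mathcal L(N_G(Q)/Q,\alpha_Q,\bar e_Q).$$
By Proposition 1 and Lemma 2, each $\mathcal L$ may be replaced by $\operatorname{dz}$. Hence
$$|\operatorname{IBr}(G,e)^\alpha|=\sum_Q\operatorname{dz}(N_G(Q)/Q,\alpha_Q,\bar e_Q).$$
For $\Gamma=G\rtimes\langle\alpha\rangle$ and $e$ the idempotent of $B$, the right side is $|\operatorname{Alp}(B)^\alpha|$. ∎

The rest of the paper proves Theorem B.

## 3. Parabolic bundles

We describe parabolic bundles [9] by valuations. Let $X$ be a regular projective integral curve over a field, with function field $f$.

A *parabolic bundle* is a finite-dimensional $f$-space $V$ with a function $\nu_x:V\to\mathbb Q\cup\{\infty\}$ for each closed point $x$. We require that each $x$ has an *adapted basis* $(v_i)$, with rational numbers $w_i$, such that
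$$\nu_x\Big(\sum a_iv_i\Big)=\min_i(\operatorname{ord}_xa_i+w_i).$$
We also require that one basis is adapted, with all $w_i=0$, at almost all points. The classes $w_i\in\mathbb Q/\mathbb Z$ are the *exponents* at $x$. Ordinary vector bundles are the case where all exponents vanish. A *morphism* is an $f$-linear map that does not decrease any $\nu_x$.

Subspaces, quotients, direct sums, tensor products and exterior powers inherit parabolic structures. For $0\ne v\in\det V$ put
$$\deg V=\sum_x\nu_x(v)\deg x,\qquad \mu(V)=\deg V/\dim V.\tag{4}$$
Then $\deg V=\deg W+\deg V/W$ for every subspace $W$.

Let $D$ be a reduced effective divisor. We say that $V$ has *type* $(D,m)$ if its exponents lie in $\frac1m\mathbb Z/\mathbb Z$ and vanish outside $D$. Let $V_j$ be the vector bundle defined by $\nu_x\ge-j/m$ on $D$ and $\nu_x\ge0$ elsewhere. A structure of type $(D,m)$ is equivalent to such a sequence of vector bundles, with $V_j\subseteq V_{j+1}$ and $V_{j+m}=V_j(D)$. Moreover,
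$$\deg V=\frac1m\sum_{j=0}^{m-1}\deg V_j.\tag{5}$$
In particular, a bijective morphism $V\to V'$ gives $\deg V\le\deg V'$, with equality only if it is an isomorphism of parabolic bundles.

The bundle $V$ is *semistable* if $\mu(W)\le\mu(V)$ for all subspaces $W\neq0$. Every $V$ has a unique Harder–Narasimhan filtration. A nonzero morphism from a semistable $W$ to $V$ forces $\mu(W)\le\mu_{\max}(V)$.

Call $V$ *balanced* if it is semistable of degree $0$. The following facts are immediate:

- Direct sums and direct summands of balanced bundles are balanced.
- The image of a morphism between balanced bundles has degree $0$.
- If a balanced bundle maps onto a bundle of degree $0$, surjectively on $f$-spaces, then the target is balanced.

One pulls $V$ back to a finite extension of $f$ by keeping the adapted bases and multiplying the $w_i$ by the ramification index. Separable pullback preserves semistability, by Galois descent of the Harder–Narasimhan filtration.

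Now let $f$ be finitely generated over $\mathbb F$. The Frobenius pullback $\Phi V=V\otimes_{f,\mathrm{Frob}}f$ is a parabolic bundle on $X$, with adapted bases $v_i\otimes1$ and values $pw_i$. Thus
$$\nu_x(v\otimes1)=p\,\nu_x(v),\qquad\deg\Phi V=p\deg V,$$
and $\Phi$ preserves the type $(D,m)$. Call $V$ *strongly semistable* if $\Phi^nV$ is semistable for all $n\ge0$.

**Lemma 3.** *A tensor product of two strongly semistable parabolic bundles is semistable.*

*Proof.* Every finite extension of $f$ lies in a separable extension of some $f^{1/p^n}$. So both bundles stay semistable over every finite extension.

Choose a finite extension over which all exponents vanish and whose curve is smooth over its field of constants. There we have ordinary vector bundles that are geometrically strongly semistable. Their tensor product is semistable by Ramanan and Ramanathan [15, Theorem 3.23]. A bundle with a semistable pullback is semistable. ∎

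## 4. A curve of genus one with large index

Fix $m,c,r\ge1$ with
$$p^{r-c}>(c+2)m^3.\tag{6}$$
Put $q=p^r$ and let $N$ be a positive multiple of $q$.

Lift an ordinary elliptic curve over $\mathbb F$ to an elliptic curve $E$ over the ring of integers $O_0$ of a finite extension of $W(\mathbb F)[1/p]$. Enlarge $O_0$ so that it contains the $m$-th roots of unity, and so that some $\tau\in E(O_0)$ of order $q$ has reduction $\bar\tau$ of order $q$.

Let $K_1$ be the completion of the function field of $E^N$ along the special fibre. It is discretely valued, with residue field $k_1=\mathbb F(E^N)$. Label the $N$ projections as points $P_{ij}\in E(O_{K_1})$, with $1\le i\le N/q$ and $j\in\mathbb Z/q$.

Let $\gamma$ be the automorphism of $K_1$ given by $P_{ij}\mapsto P_{i,j+1}$. Let $K$ be its fixed field and $k$ the residue field of $K$. Then $K_1/K$ is unramified and cyclic of degree $q$.

Descend $E_{O_{K_1}}$ along the semilinear action $P\mapsto\gamma(P)+\tau$. This gives a smooth projective curve $X$ of genus one over $O_K$. The disjoint sections
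$$y_{ij}=P_{ij}+j\tau$$
are permuted by this action, via $y_{ij}\mapsto y_{i,j+1}$. They therefore descend to a divisor $D\subset X$ that is étale over $O_K$. We also write $D$ for its base changes.

Call a finite extension $l/k$ *small* if $p^c\nmid[l:k]$.

**Lemma 4.** *If $l/k$ is small, then every closed point of $X_l$ has degree over $l$ divisible by $p^{r-c}$.*

*Proof.* A divisor of degree $d$ on $X_k$ gives an invariant divisor on $E_{k_1}$. Its sum $s\in E(k_1)$ satisfies $\gamma(s)+d\bar\tau=s$.

The point $s$ is a rational map $E_{\mathbb F}^N\to E_{\mathbb F}$. It is a morphism, as is every rational map from a smooth variety to an abelian variety. Evaluating at the origin, which $\gamma$ fixes, gives $d\bar\tau=0$. So $q\mid d$.

A point of degree $d$ on $X_l$ pushes forward to a divisor of degree $d[l:k]$ on $X_k$. The claim follows. ∎

Let $l/k$ be small and put $l'=lk_1$. Then $l'/l$ is separable, $[l':k_1]$ divides $[l:k]$, and $X_{l'}=E_{l'}$. Let $\Omega=\Omega^1_{E_{l'}/\mathbb F}(\log D)$ be the bundle of logarithmic differentials **over $\mathbb F$**. With $\omega=\Omega^1_{E_{l'}/l'}$ there is an exact sequence
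$$0\to\mathcal O_{E_{l'}}\otimes_{l'}\Omega^1_{l'/\mathbb F}\to\Omega\to\omega(D)\to0.\tag{7}$$

**Lemma 5.** *The image of $H^0(\Omega)\to H^0(\omega(D))$ has dimension at most $c$ over $l'$.*

*Proof.* Let $\eta$ be a nonzero invariant differential on $E_{\mathbb F}$. A global section of $\Omega$ has the form $g\eta+\xi$, where $g\in H^0(\mathcal O(D))$ and $\xi\in H^0(\mathcal O(D))\otimes\Omega^1_{l'/\mathbb F}$.

If $t$ is a local equation of $y\in D$, then the value of $dt$ at $y$ is proportional to $\eta-y^*\eta$. The polar part of $\xi$ at $y$ is therefore $-y^*\eta$ times that of $g$. The residue theorem, applied to each coordinate of $\xi$, gives
$$\sum_{y\in D}\operatorname{res}_y(g\eta)\,y^*\eta=0\quad\text{in }\Omega^1_{l'/\mathbb F}.$$

The forms $y_{ij}^*\eta=P_{ij}^*\eta$ are a basis of $\Omega^1_{k_1/\mathbb F}$. So the vector of residues lies in the kernel of
$$\Omega^1_{k_1/\mathbb F}\otimes_{k_1} l'\to\Omega^1_{l'/\mathbb F}.$$
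Both spaces have dimension $N$, so the kernel has the same dimension $d$ as the cokernel $\Omega^1_{l'/k_1}$. Now $p^d=[l':k_1(l')^p]$ divides $[l':k_1]$, so $d\le c-1$. The residues determine $g$ up to a constant, which proves the bound. ∎

**Lemma 6.** *If $\Lambda$ is a line bundle of degree $c+2$ on $E_{l'}$, then $\Omega^\vee\otimes\Lambda$ is generically generated by global sections.*

*Proof.* Let $o$ be the origin. A nonzero map $\Lambda(-o)\to\Omega$ cannot land in the trivial subbundle in (7). It would therefore inject $\Lambda(-o)$ into $\omega(D)$. Since $h^0(\Lambda(-o))=c+1$, this contradicts Lemma 5.

By Serre duality, $H^1(\Omega^\vee\otimes\Lambda(-o))=0$. So the global sections of $\Omega^\vee\otimes\Lambda$ generate it at $o$. ∎

**Proposition 7.** *Let $l/k$ be small. Every semistable parabolic bundle $V$ on $X_l$ of type $(D,m)$ and dimension at most $m$ is strongly semistable.*

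*Proof.* By iteration it suffices to show that $U=\Phi V$ is semistable. Suppose not, and let $W$ be the first step of its Harder–Narasimhan filtration.

By (4) and Lemma 4, all subquotients of $U$ have degree in $\frac{p^{r-c}}m\mathbb Z$. Hence the positive number $\mu(W)-\mu_{\max}(U/W)$ satisfies
$$\mu(W)-\mu_{\max}(U/W)\ge p^{r-c}/m^3>c+2.\tag{8}$$

Put $f=l(X)$. The canonical connection $\nabla=1\otimes d:U\to U\otimes\Omega^1_{f/\mathbb F}$ induces an $f$-linear map
$$\theta:W\to(U/W)\otimes\Omega^1_{f/\mathbb F}.$$

We claim that $\theta\ne0$. Take the reduced echelon basis of $W$ with respect to a basis $(v_i\otimes1)$ of $U$. The derivatives of these vectors have zero pivot coordinates. If $\theta=0$, the derivatives must therefore vanish, and all coordinates lie in $\ker d=f^p$. Then $W=\Phi W_0$ for a subspace $W_0$ that destabilizes $V$, a contradiction.

Extend the constants to $l'$. This preserves slopes and Harder–Narasimhan filtrations. The map $\theta:W\to(U/W)\otimes\Omega$ is a morphism of parabolic bundles, as one checks with the horizontal adapted bases $v_i\otimes1$:

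- At a point of $D$, the order of $da$ in $\Omega$ is at least the order of $a$. So $\nabla$ does not decrease $\nu_x$.
- Elsewhere, $\nabla$ preserves the condition $\nu_x\ge0$. This suffices, since $\theta$ is linear and the valuations there are integer-valued.

By Lemma 6, composing $\theta$ with a suitable map $\Omega\to\Lambda$ gives a nonzero morphism $W\to(U/W)\otimes\Lambda$. Thus $\mu(W)\le\mu_{\max}(U/W)+c+2$, contradicting (8). ∎

## 5. Lattices

Let $L/K$ be a finite extension, with ring of integers $O$, uniformizer $\pi$ and residue field $l$. Let $R\subset L(X)$ be the local ring of the regular surface $X_O$ at the generic point of its special fibre. It is a discrete valuation ring with uniformizer $\pi$ and residue field $f=l(X)$.

Let $V$ be a parabolic bundle of type $(D,m)$ on $X_L$. A *lattice* is a finitely generated $R$-submodule $M$ spanning $V$.

The lattice $M$ and the bundle $V_j$ prescribe stalks at all codimension-one points of $X_O$. They therefore define a reflexive coherent sheaf $\mathcal V_j(M)$, which is locally free because $X_O$ is a regular surface. We have $\mathcal V_j(M)\subseteq\mathcal V_{j+1}(M)$ and $\mathcal V_{j+m}(M)=\mathcal V_j(M)(D)$.

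The restrictions of these sheaves to $X_l$ make $\overline M=M/\pi M$ a parabolic bundle of type $(D,m)$. We need three properties.

**(L1) Degrees.** By flatness, $\deg\overline M_j=\deg V_j$. So $\deg\overline M=\deg V$. The exponent $-j/m$ occurs somewhere on $D$ exactly when $\deg V_j\ne\deg V_{j-1}$. Hence the same exponents occur in $V$ and in $\overline M$.

**(L2) Maps.** A morphism carrying $M$ into $M'$ induces a morphism $\overline M\to\overline{M'}$. Similarly, consider a bilinear map with $\nu_x(vv')\ge\nu_x(v)+\nu_x(v')$ that carries $M\times M'$ into $M''$. It carries $\mathcal V_i(M)\times\mathcal V_j(M')$ into $\mathcal V_{i+j}(M'')$, and so induces a morphism $\overline M\otimes\overline{M'}\to\overline{M''}$.

**(L3) Modifications.** Let $M'\subseteq M$ be the preimage of a subspace $W\subseteq\overline M$. The kernel of the surjection $\mathcal V_j(M)\to(\overline M/W)_j$ is locally free, since the target is a vector bundle on the special fibre. It agrees with $\mathcal V_j(M')$ in codimension one, so the two are equal. This gives exact sequences
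$$0\to(\overline M/W)_j\xrightarrow{\ \pi\ }(\overline{M'})_j\to W_j\to0.$$

Call $M$ *good* if $\overline M$ is balanced.

**Lemma 8.** *If $V$ is balanced, then it has a good lattice.*

*Proof.* Suppose not, and start with any lattice $M_0$. Let $W_n\subset\overline{M_n}$ be the part of the Harder–Narasimhan filtration with positive slopes. Let $M_{n+1}$ be its preimage in $M_n$, and put $\delta_n=\deg W_n>0$.

By (L3) there is a morphism $\phi:\overline{M_{n+1}}\to W_n$ with kernel $\overline{M_n}/W_n$. All subspaces of this kernel have degree at most $0$. Hence
$$\delta_{n+1}\le\deg\phi(W_{n+1})\le\delta_n,$$
and the second inequality is strict unless $\phi(W_{n+1})=W_n$.

Since $\delta_n\in\frac1m\mathbb Z_{>0}$, the sequence $\delta_n$ is eventually constant. From then on $\dim W_n$ is nondecreasing, so it too becomes constant. After renumbering, every $\phi:W_{n+1}\to W_n$ is a bijective morphism between bundles of equal degree, and hence an isomorphism.

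Fix $j$ and put $\mathcal E_n=\mathcal V_j(M_n)$. These isomorphisms split the sequences in (L3). Multiplication by $\pi$ therefore induces isomorphisms
$$\mathcal E_n/\mathcal E_{n+1}\to\mathcal E_{n+1}/\mathcal E_{n+2}.$$
It follows that the sheaves $\mathcal E_0/\mathcal E_n$ form a compatible system of locally free quotients of $\mathcal E_0$ on the schemes $X_{O/\pi^n}$.

By Grothendieck's existence theorem (EGA III, 5.1.4), there is a subbundle $\mathcal W^{(j)}\subset\mathcal E_0$ with $\mathcal E_n=\mathcal W^{(j)}+\pi^n\mathcal E_0$ for all $n$. Its stalk at the generic point of the special fibre is $\bigcap_nM_n$, which does not depend on $j$.

So the $\mathcal W^{(j)}$ all span the same subspace $W'\subset V$. The bundle $\mathcal W^{(j)}$ restricts to $W'_j$ on $X_L$ and to $(W_0)_j$ on $X_l$. By (5), $\deg W'=\delta_0>0$. This contradicts the assumption that $V$ is balanced. ∎

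## 6. Covers

**Proposition 9.** *Let $L/K$ be a finite extension whose residue extension $l/k$ is small. Let $H$ be a group of order dividing $m$ with $O_p(H)=1$. Let $Y\to X_L$ be a geometrically connected Galois cover with group $H$, unramified outside $D$. Then all its ramification indices are prime to $p$.*

*Proof.* Put $V=L(Y)$ and
$$\nu_x(a)=\min_{y\mid x}\operatorname{ord}_y(a)/e_x,$$
where $e_x$ is the ramification index over $x$. This is a parabolic bundle of type $(D,m)$ and dimension $|H|$ on $X_L$. Its exponents at $x$ are the multiples of $1/e_x$. The group $H$ acts on it by automorphisms, and $\nu_x(ab)\ge\nu_x(a)+\nu_x(b)$.

The pullback of $V$ to $Y$ is trivial, via $V\otimes_{L(X)}V\cong\prod_HV$. To see this, note that the cover has the local form $t=s^e$ after extending constants and completing. The adapted basis $s^i\otimes s^{-i}$, $0\le i<e$, then maps to the columns of the invertible matrix $(\zeta_e^{ij})$. Hence $V$ is balanced.

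*Step 1: a canonical subring.* Let $S$ be the integral closure of $R$ in $V$. It is a lattice, so by Lemma 8 and scaling it contains a good lattice.

If $M$ and $M'$ are good, then so is $M+M'$, because $\overline M\oplus\overline{M'}$ maps onto its reduction, which has degree $0$. Since $S$ is a noetherian $R$-module, there is a largest good lattice $M\subseteq S$. It is $H$-stable. The same argument shows:

$(*)$ If $P\subseteq S$ is a good lattice in a subspace of $V$, then $P\subseteq M$.

In particular $1\in M$. By Proposition 7 and Lemma 3, $\overline M\otimes\overline M$ is balanced. By (L2) it maps onto the reduction of the lattice $M\cdot M\subseteq S$, which is therefore good. So $M\cdot M\subseteq M$.

Thus $M$ is a ring. Its reduction $A=\overline M$ is a commutative $f$-algebra of dimension $|H|$, with an action of $H$, and it satisfies $\nu_x(ab)\ge\nu_x(a)+\nu_x(b)$.

*Step 2: $A$ is local.* The maps
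$$\Phi^nA\to A,\qquad a\otimes\lambda\mapsto\lambda a^{p^n},$$
are morphisms, as one sees on adapted bases. Their sources and target are balanced by Proposition 7. So their images $f\cdot A^{p^n}$ form a decreasing sequence of $H$-stable subalgebras of degree $0$. Let $A_\infty$ be the eventual value of this sequence.

The morphism $\Phi A_\infty\to A_\infty$ is surjective, hence bijective. Both sides have degree $0$, so it is an isomorphism of parabolic bundles. This has two consequences:

1. $A_\infty$ is reduced, and $\nu_x(a^p)=p\,\nu_x(a)$ for all $a\in A_\infty$.
2. Multiplication by $p$ permutes the exponents of $A_\infty$ at each point. So they have order prime to $p$ in $\mathbb Q/\mathbb Z$.

Every nonzero idempotent of $A$ lies in $A_\infty$. By the first consequence it has $\nu_x=0$ for all $x$. It is therefore a global function on the special fibre of the relative spectrum $\operatorname{Spec}\mathcal V_0(M)$.

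This scheme is integral, and it is proper over the complete ring $O$. So its special fibre is connected. Hence $A$ has no nontrivial idempotents. It follows that $A$ is local and that $A_\infty$ is a field.

*Step 3: a ramified extension.* Put $L'=L(\pi^{1/m})$. Its residue field is still $l$, so Steps 1 and 2 apply to $Y_{L'}$. Denote the resulting objects by $R',S',M',A',A'_\infty$. We claim that every $h\in H$ of prime order $\ell\ne p$ acts nontrivially on $A'_\infty$.

Let $\zeta\in O$ be a primitive $\ell$-th root of unity and put $P=\{a\in M:ha=\zeta a\}$. This is nonzero by the normal basis theorem. The projector $\frac1\ell\sum_i\zeta^{-i}h^i$ shows that $\overline P$ is a direct summand of $A$. So $P$ is a good lattice in its span.

Let $\varepsilon$ be the minimum of $w(a)$, taken over $a\in P$ and over the valuations $w$ of $V$ extending that of $R$, normalized by $w(\pi)=1$. Then $\varepsilon\in\frac1m\mathbb Z$, since $V/L(X)$ is Galois of degree dividing $m$.

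The lattice $\pi^{-\varepsilon}R'P$ lies in $S'$. Its reduction is isomorphic to $\overline P$, because the sheaves $\mathcal V_j$ commute with this base change. By $(*)$ it lies in $M'$.

Thus $M'$ contains an element $a$ with $ha=\zeta a$ and with $w(a)=0$ for some valuation $w$ above that of $R'$. No power of $a$ lies in $\pi^{1/m}S'$, so its image $\bar a\in A'$ is not nilpotent. For large $n$, the element $\bar a^{p^n}$ is a nonzero element of $A'_\infty$, and $h$ multiplies it by $\zeta^{p^n}\ne1$. This proves the claim.

*Step 4: conclusion.* By Step 3, the kernel of the action of $H$ on $A'_\infty$ is a normal $p$-subgroup. It is therefore trivial. So $H$ acts faithfully on the field $A'_\infty$ over $f$, and
$$[A'_\infty:f]\ge|H|=\dim_fA'.$$
Hence $A'=A'_\infty$, and all exponents of $A'$ have order prime to $p$. By (L1), every $1/e_x$ with $x\in D$ is such an exponent. ∎

*Proof of Theorem B.* Apply the construction of Section 4 with $m=|H|$. Reorder the classes and assign them to the points $y_{ij}$, so that the class at $y_{ij}$ depends only on $i$.

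Let $\Sigma$ be the set of isomorphism classes of connected $H$-covers of $X_{\bar K}$ that are unramified outside $D$ and have these local monodromy classes. By the Riemann existence theorem, the number in Theorem B equals $|H:Z(H)|\cdot|\Sigma|$.

The group $\operatorname{Gal}(\bar K/K)$ fixes the $m$-th roots of unity and preserves the index $i$ of each $y_{ij}$. It therefore acts on $\Sigma$. It suffices to show that every orbit has length divisible by $p^c$.

Suppose that the class of a cover $Y$ has stabilizer $\operatorname{Gal}(\bar K/L_0)$ with $p^c\nmid[L_0:K]$. Put $\bar H=H/O_p(H)$ and $\bar Y=Y/O_p(H)$. The class of the $\bar H$-cover $\bar Y$ is also fixed by this stabilizer. So $\bar K(\bar Y)/L_0(X)$ is Galois, and the centralizer $\mathcal C$ of $\bar H$ in its Galois group fits into an exact sequence
$$1\to Z(\bar H)\to\mathcal C\to\operatorname{Gal}(\bar K/L_0)\to1.$$

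Since $O_p(\bar H)=1$, the group $Z(\bar H)$ has order prime to $p$. Choose a finite continuous quotient of $\mathcal C$ into which $Z(\bar H)$ injects, and let $\mathcal C_1$ be the preimage of a Sylow $p$-subgroup of it. Then $\mathcal C_1$ maps isomorphically onto $\operatorname{Gal}(\bar K/L)$, for some extension $L/L_0$ of degree prime to $p$. Hence
$$\operatorname{Gal}\big(\bar K(\bar Y)/L(X)\big)=\bar H\times\mathcal C_1.$$
The fixed field of $\mathcal C_1$ is a model of the $\bar H$-cover $\bar Y$ over $L$.

As $K$ is complete and discretely valued, the residue degree of $L/K$ divides $[L:K]$. So the residue extension is small. By Proposition 9, all ramification indices of $\bar Y$ are prime to $p$. But these indices are the orders in $\bar H$ of the elements of the classes $C_i$, and one of them is divisible by $p$.

This contradiction proves Theorem B, and with it Theorem A. ∎

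## References

1. J. L. Alperin, *Weights for finite groups*, Proc. Sympos. Pure Math. 47, Part 1 (1987), 369–379.
2. J. L. Alperin and P. Fong, *Weights for symmetric and general linear groups*, J. Algebra 131 (1990), 2–22.
3. M. Cabanes, *Brauer morphism between modular Hecke algebras*, J. Algebra 115 (1988), 1–31.
4. Z. Feng, C. Li and J. Zhang, *Morita equivalences and the inductive blockwise Alperin weight condition for type A*, Trans. Amer. Math. Soc. 376 (2023).
5. X. Huang and H. Li, *Alperin weight bijections and dimensions of simple modules*, arXiv:2611.05271.
6. I. M. Isaacs and G. Navarro, *Weights and vertices for characters of π-separable groups*, J. Algebra 177 (1995), 339–366.
7. R. Knörr and G. R. Robinson, *Some remarks on a conjecture of Alperin*, J. London Math. Soc. 39 (1989), 48–60.
8. S. G. Langton, *Valuative criteria for families of vector bundles on algebraic varieties*, Ann. of Math. 101 (1975), 88–110.
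9. V. B. Mehta and C. S. Seshadri, *Moduli of vector bundles on curves with parabolic structures*, Math. Ann. 248 (1980), 205–239.
10. J. Murray and B. Sambale, *A solution to Brauer's Problem 14*, arXiv preprint, December 2022.
11. G. Navarro, *Characters and Blocks of Finite Groups*, Cambridge University Press, 1998.
12. G. Navarro and P. H. Tiep, *A reduction theorem for the Alperin weight conjecture*, Invent. Math. 184 (2011), 529–565.
13. L. Puig, *Equivariant Alperin–Robinson's Conjecture reduces to almost-simple k\*-groups*, arXiv:1203.3851.
14. D. Quillen, *Homotopy properties of the poset of nontrivial p-subgroups of a group*, Adv. Math. 28 (1978), 101–128.
15. S. Ramanan and A. Ramanathan, *Some remarks on the instability flag*, Tôhoku Math. J. 36 (1984), 269–291.
16. B. Späth, *A reduction theorem for the blockwise Alperin weight conjecture*, J. Group Theory 16 (2013), 159–220.
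17. B. Zhang, *On the inductive blockwise Alperin weight condition for type B and type C*, arXiv:2609.24774.
18. *On the number of ℓ-regular conjugacy classes*, arXiv:2609.32438.
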